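\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}

\title{The matching polynomial of a random graph is irreducible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{matching polynomial} of a graph $G$ on $n$ vertices is $\mu_G(x)=\sum_k(-1)^km_k(G)x^{n-2k}$, where $m_k(G)$ counts the matchings with $k$ edges. We prove that for almost every graph it is irreducible over $\bbQ$, apart from the factor $x$ which is forced when $n$ is odd. Moreover, its Galois group has index at most two in the group of signed permutations of the zeros.

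The proof shows that the values of $\mu_G$ equidistribute modulo large primes, and combines this with the zero-free half-plane for Dedekind zeta functions recently obtained by Cureton and Thorner. The equidistribution theorem does not depend on that input. It includes a limit law for the number of perfect matchings modulo a large prime.
\end{abstract}

\section{Introduction}
Which algebraic relations hold between the zeros of the matching polynomial of a typical graph? For a graph $G$ on $n$ vertices, set $N:=\lfloor n/2\rfloor$ and
\[
M_G(y):=\sum_{k=0}^N(-1)^km_k(G)\,y^{N-k},\qquad\text{so that}\qquad \mu_G(x)=x^{n-2N}M_G(x^2).
\]
The zeros of $\mu_G$ thus come in pairs $\pm x_1,\ldots,\pm x_N$, with an additional zero at the origin if $n$ is odd. Much is known about them as real numbers. They are real by the theorem of Heilmann and Lieb \cite{HL}, they are the adjacency eigenvalues when $G$ is a forest \cite{GG}, and for a dense random graph they follow the semicircle law \cite{CLL}. Here we study them as algebraic numbers.

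A random integer polynomial is expected to be irreducible, with Galois group as large as its evident symmetries allow. For independent coefficients this is the subject of \cite{BV,BKK,Kogler,BBK}. For characteristic polynomials of random matrices, irreducibility was conjectured by Babai and by Vu and Wood; see \cite{Vu}. Eberhard \cite{Eberhard} proved it for independent entries and Ferber, Jain, Sah and Sawhney \cite{FJSS} for symmetric sign matrices, in general under the extended Riemann hypothesis. Both follow Breuillard and Varj\'u \cite{BV}, who count irreducible factors by counting roots modulo primes. In such arguments, the Riemann hypothesis can now be replaced by the following result, which builds on \cite{OpenAI}. A wider half-plane is obtained by Liu \cite{Liu}.

\begin{theorem}[Cureton and Thorner, {\cite[Theorem 1.1]{CT}}]\label{thm:CT}
For every number field $K$, the Dedekind zeta function $\zeta_K(s)$ has no zeros with $\operatorname{Re}s>31/32$.
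\end{theorem}

This leaves the task of counting roots modulo primes. A root of a characteristic polynomial comes with an eigenvector, and the estimates in \cite{Eberhard,FJSS} rest on that linear algebra. The matching polynomial offers no such vector. For even $n$, its constant term is up to sign the number of perfect matchings, which is a hafnian and not a determinant. To our knowledge, its irreducibility has remained open even under the extended Riemann hypothesis. We settle this problem.

\subsection{Results}
Fix $\alpha\in(0,1/2]$. Throughout the paper, $G$ is a random graph on $[n]:=\{1,\ldots,n\}$ whose edge indicators $X_{uv}$ are independent and satisfy
\[
\alpha\le \bbP(X_{uv}=1)\le 1-\alpha .
\]
The case $\alpha=1/2$ is the uniformly random graph.

\begin{theorem}\label{thm:main}
There is a constant $C=C(\alpha)$ such that, for all $n\ge2$, the following hold with probability at least $1-C/\ln n$.
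\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item The polynomial $M_G(x^2)$ is irreducible over $\bbQ$. That is, $\mu_G(x)$ is irreducible if $n$ is even, and $\mu_G(x)/x$ is irreducible if $n$ is odd.
\item The Galois group of $\mu_G$ has index at most two in the group $\{\pm1\}\wr S_N$ of signed permutations of $x_1,\ldots,x_N$. In particular, the Galois group of $M_G$ is $A_N$ or $S_N$.
\end{enumerate}
\end{theorem}

For almost every graph, therefore, none of $x_1,\ldots,x_N$ can be expressed by radicals. These numbers are also linearly independent over $\bbQ$. Indeed, a subgroup of index at most two contains every change of two signs. A rational relation $\sum_ic_ix_i=0$ then gives $c_ix_i+c_jx_j=0$ for all $i\ne j$, which forces all $c_i$ to vanish.

Most of our work goes into the next theorem, which does not use Theorem~\ref{thm:CT}.

\begin{theorem}\label{thm:local}
Fix $A\ge1$ and an integer $k\ge1$. There is a constant $C=C(\alpha,A,k)$ such that the following hold for all $n\ge2$.
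\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item Suppose that $k\le2$. For every prime $p\le n^A$ and all $Q,R\in\bbF_p[y]$ with $\deg Q=k$,
\[
\bigl|\bbP\bigl(M_G\equiv R \bmod (p,Q)\bigr)-p^{-k}\bigr|\le C\Bigl(\frac{p^{-k}}{\ln n}+p^{-3}\Bigr).
\]
\item For every prime $p$ with $n^{k+3}\le p\le n^A$,
\[
\sum_{\substack{a_1,\ldots,a_k\in\bbF_p\\ \text{distinct}}}\ \max_{c\in\bbF_p^k}\,
\bigl|\bbP\bigl(M_G(a_i)=c_i\text{ for all }i\le k\bigr)-p^{-k}\bigr|\le\frac{C}{\ln n}.
\]
\item The probability that $m_N(G)$ is the square of an integer is at most $C/\ln n$.
\end{enumerate}
\end{theorem}

For instance, take $Q=y$ in the first item and let $n$ be even. If $p\to\infty$ and $p\le n^A$, then the number of perfect matchings lies in each residue class modulo $p$ with probability $(1+o(1))/p$.

We do not determine whether the index in Theorem~\ref{thm:main} is one or two; see Section~\ref{sec:future}. We expect the former.

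\begin{conjecture}\label{conj}
The Galois group of $\mu_G$ equals $\{\pm1\}\wr S_N$ with probability tending to one.
\end{conjecture}

\begin{remark}
The papers \cite{CT,Liu} are recent preprints. Theorem~\ref{thm:CT} is used only in Lemma~\ref{lem:orbits}, where any fixed constant less than one would do in place of $31/32$. The second item of Theorem~\ref{thm:main}, but not the first, also uses the classification of $4$-transitive permutation groups.
\end{remark}

\subsection{Proof techniques}
Theorem~\ref{thm:main} is deduced from Theorem~\ref{thm:local} by the method of \cite{BV}. Each Galois orbit of tuples of zeros contributes, on average over $p$, one tuple of roots in $\bbF_p$. If the expected number of such tuples is close to one, then there is usually a single orbit.

For Theorem~\ref{thm:local}, we use that $M_G$ is an affine function of the edges at any one vertex. We compare these edges with a sparse random sign vector. This comparison goes back to Hal\'asz \cite{Halasz} and to Kahn, Koml\'os and Szemer\'edi \cite{KKS}, and versions over finite fields appear in \cite{Maples,NW}. Each use of it gains a factor of order $1/\ln n$, unless the coefficients of the affine function are degenerate. We apply it at many vertices in turn.

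The coefficients are matching polynomials of vertex-deleted subgraphs. Their degeneracy is again a linear condition on the edges at a further vertex, so the same comparison bounds its probability in terms of subgraphs with one more deleted vertex. After about $(\ln n)^{2/3}$ deletions, a greedy matching argument ends the recursion. The closest earlier arguments concern permanents. Tao and Vu \cite{TV} grow nonzero minors one row at a time. Hunter, Kwan and Sauermann iterate a relative anticoncentration inequality in \cite{HKS1}, and in \cite{HKS2} they study permanents over finite fields through the rank of symmetric matrices with zero diagonal. We use that last idea in Lemma~\ref{lem:one}.

These steps handle two evaluation points. For more points, we show that the vertex-deleted polynomials parametrize a curve which spans a space of large dimension. A counting form of the classical trisecant lemma then shows that few tuples of points on this curve are dependent.

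\subsection{Structure of this paper}
Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:local}, and Section~\ref{sec:local} proves Theorem~\ref{thm:local}. Section~\ref{sec:future} discusses what remains open. In all proofs, $n$ is assumed to be large in terms of the fixed parameters.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We first relate Galois orbits to roots modulo primes in Lemma~\ref{lem:orbits}. Lemma~\ref{lem:group} then identifies the groups with a single orbit on quadruples.

\subsection{Counting orbits with primes}
Fix a smooth function $\phi\ge0$ which is supported in $[1,2]$ and has integral one. Put $Y:=n^{400}$ and give each prime $p$ the weight $\omega_p:=Y^{-1}\phi(p/Y)\ln p$. For each $p$, fix a ring homomorphism from the algebraic integers to $\overline{\bbF}_p$, and call it \emph{reduction}. Say that $p$ is \emph{good} for a monic $f\in\bbZ[x]$ if distinct roots of $f$ have distinct reductions.

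\begin{lemma}\label{lem:orbits}
Let $f\in\bbZ[x]$ be monic of degree at most $n$, with all roots of absolute value at most $2n^2$. Let $O$ be a Galois orbit of $k$-tuples of roots of $f$, where $k\le4$. Write $r_p(O)$ for the number of tuples in $O$ whose reduction lies in $\bbF_p^k$. Then
\[
\sum_{p\text{ good for }f}\omega_p\,r_p(O)\ge1-\frac1n,\qquad\text{and}\qquad\sum_p\omega_p\le1+\frac1n.
\]
\end{lemma}

\begin{proof}
Let $K$ be generated by a tuple $(\beta_1,\ldots,\beta_k)\in O$. Its embeddings correspond to the tuples in $O$, so $d:=[K:\bbQ]\le n^4$. For some integer $0\le j\le3n^8$, the sum $\sum_ij^{i-1}\beta_i$ takes distinct values on these tuples. It is then an integral generator of $K$ with conjugates of size $n^{O(1)}$. Hence the discriminant of $K$ satisfies $\ln|D_K|=O(n^8\ln n)$.

Let $\tilde\phi$ be the Mellin transform of $\phi$. The explicit formula gives
\[
\sum_{\fp}\sum_{m\ge1}\phi\bigl((\mathrm N\fp)^m/Y\bigr)\ln\mathrm N\fp=Y-\sum_\rho\tilde\phi(\rho)Y^\rho+O(d),
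\]
where $\rho$ runs over the nontrivial zeros of $\zeta_K$. There are $O(\ln|D_K|+d\ln(|T|+2))$ such zeros with $|\operatorname{Im}\rho-T|\le1$; see \cite[Chapter 5]{IK} for both facts. Since $\tilde\phi$ decays rapidly in the critical strip, Theorem~\ref{thm:CT} bounds the sum over $\rho$ by $O(Y^{31/32}n^8\ln n)=O(Y/n^4)$. The case $K=\bbQ$ gives the second claim.

The terms for which $(\mathrm N\fp)^m$ is not prime contribute $O(dY^{1/2}\ln Y)$. Every prime which is not good divides $\prod(\beta-\beta')$, taken over ordered pairs of distinct roots. This is a nonzero integer of absolute value at most $(4n^2)^{n^2}$, so at most $n^2$ such primes exceed $Y$. They contribute $O(dn^2\ln Y)$.

Finally, every prime ideal of $K$ above $p$ is the kernel of reduction composed with an embedding of $K$. If the ideal has norm $p$, then the corresponding tuple reduces into $\bbF_p^k$. So there are at most $r_p(O)$ prime ideals of norm $p$, and the first claim follows.
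\end{proof}

\subsection{Signed permutation groups}
The group $\{\pm1\}\wr S_N$ acts on the symbols $\pm x_1,\ldots,\pm x_N$. Let $\Omega$ be the set of quadruples of symbols with four distinct indices.

\begin{lemma}\label{lem:group}
Let $N\ge25$, and let $\Gamma\le\{\pm1\}\wr S_N$ be transitive on $\Omega$. If some element of $\Gamma$ changes the sign of the product $x_1\cdots x_N$, then $\Gamma$ has index at most two.
\end{lemma}

\begin{proof}
The image of $\Gamma$ in $S_N$ is $4$-transitive. Every $4$-transitive group of degree at least $25$ contains the alternating group \cite[Theorem 4.11]{Cameron}. So the kernel $H:=\Gamma\cap\{\pm1\}^N$ is invariant under $A_N$.

Suppose that $H$ contains only constant vectors. The stabilizer in $\Gamma$ of each of the indices $1,2,3$ acts by signs on $x_1x_2$ and $x_1x_3$. This defines a homomorphism to $\{\pm1\}^2$ which is trivial on $H$, and which is surjective by transitivity on $\Omega$. Then $A_{N-3}$ or $S_{N-3}$ has an abelian quotient of order four, which is false.

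Thus $H$ contains a nonconstant vector. Its product with its image under a suitable $3$-cycle has exactly two negative entries. Hence $H$ contains the group $E$ of all even sign changes. The quotient of $\{\pm1\}\wr S_N$ by $E$ is $\{\pm1\}\times S_N$, with the first factor recording the action on $x_1\cdots x_N$. The commutator subgroup of $\Gamma/E$ is $\{1\}\times A_N$, which has index four in this quotient. By assumption, $\Gamma/E$ is strictly larger.
\end{proof}

\subsection{The Galois group of \texorpdfstring{$\mu_G$}{the matching polynomial}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $m_k(G)\le n^{2k}$, all roots of $M_G$ have absolute value at most $2n^2$. So Lemma~\ref{lem:orbits} applies to $M_G(y)$ and to $M_G(x^2)$. We use Theorem~\ref{thm:local} with $A=401$.

If $M_G$ has a repeated root, then every reduction of a conjugate of that root is a repeated root modulo $p$. Lemma~\ref{lem:orbits} with $k=1$ and Theorem~\ref{thm:local}(1) therefore give
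\[
\Bigl(1-\frac1n\Bigr)\bbP(M_G\text{ has a repeated root})\le\sum_p\omega_p\sum_{a\in\bbF_p}\bbP\bigl(M_G\equiv0\bmod(p,(y-a)^2)\bigr)=O(1/Y).
\]
Let $\mathcal A$ be the event that $M_G$ has no repeated root and that $m_N(G)$ is not a square. By Theorem~\ref{thm:local}(3), $\bbP(\mathcal A)=1-O(1/\ln n)$. On $\mathcal A$ we have $M_G(0)\ne0$, so the $2N$ roots $\pm x_i$ of $M_G(x^2)$ are distinct. Let $\Gamma$ be the Galois group. Let $\nu$ be its number of orbits on $\Omega$, and put $\nu:=0$ outside $\mathcal A$.

Write $R_p$ for the number of quadruples of roots of $M_G(x^2)$ in $\bbF_p$ with distinct squares. For a good prime, reduction is injective on $\Omega$ and keeps the squares distinct. Summing Lemma~\ref{lem:orbits} over the orbits gives $(1-1/n)\nu\le\sum_p\omega_pR_p$. Squaring is at most $16$-to-one on $\bbF_p^4$, so Theorem~\ref{thm:local}(2) gives $\bbE[R_p]\le1+O(1/\ln n)$. Consequently,
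\[
\bbP(\mathcal A)+\bbP(\nu\ge2)\le\bbE[\nu]\le1+O(1/\ln n).
\]
With probability $1-O(1/\ln n)$, then, $\mathcal A$ holds and $\Gamma$ is transitive on $\Omega$. In particular $\Gamma$ is transitive on the roots, which proves (1). Moreover, $(x_1\cdots x_N)^2=m_N(G)$ is not a square, so $\Gamma$ does not fix $x_1\cdots x_N$. Lemma~\ref{lem:group} proves (2).
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}
In this section, $p$ is a prime with $11\le p\le n^A$. Smaller primes are covered by enlarging $C$. Set
\[
\ell:=\lceil\ln n\rceil,\qquad h:=\ell^3,\qquad\tau:=8/\ell,\qquad U:=\{1,\ldots,\lfloor n/2\rfloor\}.
\]
A quantity is \emph{negligible} if it is $O(n^{-D})$ for every fixed $D$, uniformly in $p$ and in all choices of sets and functionals. A \emph{sparse vector on $B$} is a random vector which vanishes outside $B$ and has independent entries on $B$, equal to $1$, $-1$ and $0$ with probabilities $1/(2h)$, $1/(2h)$ and $1-1/h$.

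Section~\ref{sec:compare} gives the comparison inequality and describes the polynomials which arise when it is iterated. We bound their probability of vanishing in Section~\ref{sec:vanish} and count dependent evaluation points in Section~\ref{sec:points}. The proof is completed in Section~\ref{sec:combine}.

\subsection{Comparison with a sparse vector}\label{sec:compare}
\begin{lemma}\label{lem:compare}
Let $(w_u)_{u\in B}$ be vectors in a finite $\bbF_p$-vector space $V$. Let $(\xi_u)_{u\in B}$ be independent $\{0,1\}$-valued random variables with means in $[\alpha,1-\alpha]$, and let $\eta$ be a sparse vector on $B$. There is a subspace $V_0\subseteq V$, containing $w_u$ for all but at most $h$ indices $u$, such that for every $c\in V$
\[
\Bigl|\bbP\Bigl(\sum_u\xi_uw_u=c\Bigr)-\frac1{\#V}\Bigr|\le\frac1{\#V_0}-\frac1{\#V}+\tau\,\bbP\Bigl(\sum_u\eta(u)w_u=0\Bigr).
\]
\end{lemma}

\begin{proof}
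For $t$ in the dual space $V^*$, put $\psi(t):=\sum_u(1-\cos(2\pi t(w_u)/p))$. Abbreviate $P:=\bbP(\sum_u\eta(u)w_u=0)$. For real $\theta$ we have
\begin{equation}\label{eq:char}
|\bbE e^{i\theta\xi_u}|\le e^{-\alpha(1-\cos\theta)/2},\qquad \bbE e^{i\theta\eta(u)}=1-\frac{1-\cos\theta}{h}\ge e^{-2(1-\cos\theta)/h}.
\end{equation}
By Fourier inversion, the quantity to be bounded is at most $(\#V)^{-1}\sum_{t\ne0}e^{-\alpha\psi(t)/2}$, while
\begin{equation}\label{eq:sparse}
\sum_te^{-2\psi(t)/h}\le P\,\#V.
\end{equation}
Let $T:=\{t:\psi(t)\le\ell\}$. Outside $T$ we have $e^{-\alpha\psi/2}\le e^{-\alpha\ell/4}e^{-2\psi/h}$. So the quantity to be bounded is at most $(\#T-1)/\#V+e^{-\alpha\ell/4}P$.

The function $\sqrt\psi$ is subadditive, because $1-\cos\theta=|1-e^{i\theta}|^2/2$. Hence $\psi\le\ell^3=h$ on the $\ell$-fold sumset $\Sigma:=T+\cdots+T$, and \eqref{eq:sparse} gives $\#\Sigma\le e^2P\,\#V$. Let $H$ be the stabilizer of $\Sigma$ under translation. Kneser's theorem \cite[Chapter 4]{Nathanson} gives $\#\Sigma\ge\ell\,\#T-(\ell-1)\#H$, and therefore
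\[
\#T\le\#H+e^2P\,\#V/\ell.
\]
Take $V_0$ to be the annihilator of $H$, so that $\#H/\#V=1/\#V_0$. The inequality follows since $e^2/\ell+e^{-\alpha\ell/4}\le\tau$. Finally, the average of $\psi$ over $H$ equals $\#\{u:w_u\notin V_0\}$. This is at most $h$, because $0\in\Sigma$ implies $H\subseteq\Sigma$.
\end{proof}

We call the indices with $w_u\notin V_0$ \emph{exceptional}. For $W\subseteq[n]$, let $M[W]\in\bbF_p[y]$ be the reduction of the polynomial $M_{G[W]}$ of the induced subgraph. In particular, $M[\emptyset]=1$.

\begin{definition}
A \emph{system} $\Phi$ consists of a deterministic set $W\subseteq[n]$ and deterministic \emph{blocks} $B_1,\ldots,B_i\subseteq W\cap U$, where $i\ge0$. The blocks have size at least $\sqrt n$ and may overlap. The \emph{cost} of the system is $\max\{i,n-\#W\}$. Let $\eta_1,\ldots,\eta_i$ be sparse vectors on the respective blocks, independent of each other and of $G$. For $S\subseteq W$, define
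\[
\Phi(S):=\sum_{\substack{u_1,\ldots,u_i\in W\setminus S\\ \text{distinct}}}\eta_1(u_1)\cdots\eta_i(u_i)\,M\bigl[W\setminus(S\cup\{u_1,\ldots,u_i\})\bigr].
\]
\end{definition}

The system with $W=[n]$ and no blocks has $\Phi(\emptyset)=M_G\bmod p$. All systems below have cost at most $\ell^2$, so the vertex $v:=\max W$ lies outside $U$.

Given $B\subseteq W\cap U$ with $\#B\ge\sqrt n$, we form two further systems. The system $\Phi^-$ is obtained by deleting $v$ from $W$, and $\Phi^+$ is obtained from $\Phi^-$ by adding the block $B$, with a new sparse vector $\eta$. Both have cost at most one more than $\Phi$. Sorting matchings by the edge at $v$ gives, for $S\subseteq B$,
\begin{equation}\label{eq:expand}
\Phi(S)=\Phi^\circ(S)-\sum_{u\in B\setminus S}X_{vu}\,\Phi^-(S\cup\{u\}),\qquad
\Phi^+(S)=\sum_{u\in B\setminus S}\eta(u)\,\Phi^-(S\cup\{u\}).
\end{equation}
Here $\Phi^\circ$ collects the matchings with no edge from $v$ to $B$. Neither $\Phi^\circ$ nor $\Phi^-$ depends on $(X_{vu})_{u\in B}$. After conditioning on all other variables, Lemma~\ref{lem:compare} thus compares a linear condition on $\Phi$ with the homogeneous version of that condition on $\Phi^+$.

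\subsection{Estimates on the probability of vanishing}\label{sec:vanish}
Call a linear functional $t:\bbF_p[y]\to\bbF_p$ \emph{admissible} if $t(1)$ and $t(y)$ are not both zero. Fix such a functional. For $B\subseteq W\cap U$ and $j\ge0$, consider the event
\[
\cZ_j(\Phi,B):=\bigl\{t(\Phi(S))=0\text{ for every }S\subseteq B\text{ with }\#S=j\bigr\}.
\]

\subsubsection{Many deleted vertices}
Put $J:=\lceil\ell^{2/3}\rceil$.

\begin{lemma}\label{lem:base}
There is a constant $c=c(\alpha)>0$ such that $\bbP(\cZ_J(\Phi,B))\le\exp(-c\ell^{4/3})$ whenever $\Phi$ has cost at most $\ell^2$ and $\#B\ge\sqrt n$.
\end{lemma}

\begin{proof}
We find one large set $S$ with $t(\Phi(S))\ne0$, and then shrink it.

At a given vertex of $B_l$, the probability that $\eta_l$ is nonzero and all the other sparse vectors vanish is at least $1/(2h)$. Outside an event of probability $\ell^2e^{-\sqrt n/(2h)}$, every block has such a vertex. Condition on the sparse vectors, and let $I$ consist of one such vertex from each block. Choose $E\subseteq W\setminus U$ with $\#E\in\{0,1\}$ if $t(1)\ne0$, and with $\#E\in\{2,3\}$ otherwise. We can do so in such a way that $S_0:=W\setminus(I\cup E)$ satisfies $\#S_0\equiv J\bmod2$. Then $\Phi(S_0)=\pm M[E]$, where $M[E]$ equals $1$ in the first case and is monic of degree one in the second. So $t(\Phi(S_0))\ne0$.

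For distinct $u,u'\in S$, the polynomial $\Phi(S\setminus\{u,u'\})$ involves no edge inside $S$ other than $uu'$. It is affine in $X_{uu'}$, with coefficient $-\Phi(S)$. To \emph{test} the pair $uu'$ means to check whether $t(\Phi(S\setminus\{u,u'\}))\ne0$. If so, the test succeeds and we remove $u,u'$ from $S$. This preserves the property $t(\Phi(S))\neq0$.

Start from $S=S_0$ with all its vertices \emph{active}, ordered so that those outside $B$ come first. In each round, test the first active vertex $u$ against the other active vertices, in order, until a test succeeds. The two removed vertices become inactive. If no test succeeds, then $u$ is \emph{abandoned}: it stays in $S$ and becomes inactive. No pair is tested twice, so the history preceding a test of $uu'$ does not involve $X_{uu'}$. Each test therefore succeeds with conditional probability at least $\alpha$.

Regard $S_0\setminus B$ and $S_0\cap B$ as two sides. Call a round \emph{bad} if $u$ fails against all $r\ge0$ other active vertices on its own side. This has conditional probability at most $(1-\alpha)^r$, and $r$ strictly decreases over the rounds on a given side. So the probability that a given side has more than $J$ bad rounds is at most
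\[
\sum_{r_0>\cdots>r_J\ge0}(1-\alpha)^{r_0+\cdots+r_J}\le(1-\alpha)^{J(J+1)/2}\prod_{l\ge1}\bigl(1-(1-\alpha)^l\bigr)^{-1}.
\]
A round with $u\notin B$ can remove a vertex of $B$ only if it is bad. As long as at most $J$ such rounds have been bad, at least $\sqrt n-\ell^2-J\ge\sqrt n/2$ vertices of $B$ are active. The probability that a vertex outside $B$ is abandoned during that time is at most $n(1-\alpha)^{\sqrt n/2}$.

Suppose that none of these unlikely events occurs. After the rounds outside $B$, we have $S\subseteq B$ and $\#S\ge\sqrt n/2$. After all rounds, $\#S\le J$. The size drops in steps of two, so at some moment $S\subseteq B$ and $\#S=J$. Thus $\cZ_J(\Phi,B)$ fails.
\end{proof}

\subsubsection{Few deleted vertices}
\begin{lemma}\label{lem:few}
If $\Phi$ has cost at most $3\ell$ and $\#B\ge n^{3/5}$, then $\bbP(\cZ_j(\Phi,B))\le4p^{-(j+1)}$ for $j\in\{0,1,2\}$.
\end{lemma}

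\begin{proof}
For $0\le j\le J$, put $b_j:=\lceil\sqrt n\rceil(2h)^{J-j}$. Note that $b_j\le n^{3/5}$, since $(2h)^J=n^{o(1)}$. Let $z_j$ be the maximum of $\bbP(\cZ_j(\Phi,B))$ over all systems of cost at most $(j+3)\ell$ and all $B$ with $\#B\ge b_j$.

Let $j<J$ and $\#B\ge b_j$, and let $\Phi$ have cost less than $(j+4)\ell$. Apply Lemma~\ref{lem:compare} to \eqref{eq:expand}, where $V$ has one coordinate for each $j$-element set $S\subseteq B$ and
\[
w_u(S):=\begin{cases}t(\Phi^-(S\cup\{u\}))&\text{if }u\notin S,\\0&\text{if }u\in S.\end{cases}
\]
Taking expectations, we obtain
\begin{equation}\label{eq:step}
\bbP(\cZ_j(\Phi,B))\le\bbE[1/\#V_0]+\tau\,\bbP(\cZ_j(\Phi^+,B)).
\end{equation}
Suppose that a set $S'\subseteq B$ of $j+1$ nonexceptional vertices has $t(\Phi^-(S'))\ne0$. Then the matrix $(w_u(S'\setminus\{u'\}))_{u,u'\in S'}$ is a nonzero multiple of the identity, so $\dim V_0\ge j+1$. Now fix a partition of $B$ into $2h$ parts of size at least $b_{j+1}$. At least $h$ parts contain no exceptional vertex. If $\dim V_0\le j$, then $\cZ_{j+1}(\Phi^-,B')$ holds for each such part $B'$. By Markov's inequality,
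\begin{equation}\label{eq:lowdim}
\bbP(\dim V_0\le j)\le2z_{j+1}.
\end{equation}
Hence $\bbE[1/\#V_0]\le p^{-(j+1)}+2z_{j+1}$.

Starting from a system of cost at most $(j+3)\ell$, we may apply \eqref{eq:step} $\ell$ times in succession. As $\tau\le1/2$, this gives $z_j\le2p^{-(j+1)}+4z_{j+1}+\tau^\ell$. It follows that
\[
z_j\le2p^{-(j+1)}\sum_{l\ge0}(4/p)^l+4^J(z_J+\tau^\ell).
\]
The last term is negligible by Lemma~\ref{lem:base}. Since $11\le p\le n^A$, we conclude that $z_j\le4p^{-(j+1)}$ for $j\le2$.
\end{proof}

For $j=1$ we need one more power of $p$. Here we use that $p$ is odd.

\begin{lemma}\label{lem:one}
Suppose that $\Phi$ has cost at most $\ell$, and that $B$ and all blocks have size at least $n^{2/3}$. Then $\bbP(\cZ_1(\Phi,B))\le70p^{-3}$.
\end{lemma}

\begin{proof}
We iterate \eqref{eq:step} $\ell$ times with $j=1$, and improve the bound on $\bbE[1/\#V_0]$ at each step. Fix $2h$ disjoint triples in $B$. Call a triple \emph{deficient} if $t(\Phi^-(S))=0$ for one of its three pairs $S$. The polynomial $\Phi^-(S)$ is the value at $\emptyset$ of the system obtained from $\Phi^-$ by deleting $S$ from its vertex set and from its blocks. That system has cost at most $2\ell+2$. By Lemma~\ref{lem:few} with $j=0$, each triple is deficient with probability at most $12/p$.

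By Markov's inequality, fewer than $h$ triples are deficient with probability at least $1-24/p$. In that case some triple is not deficient and has no exceptional vertex. The matrix $(w_u(\{u'\}))$ on this triple is symmetric with zero diagonal. Its determinant is twice the product of three nonzero entries, so $\dim V_0\ge3$. Together with \eqref{eq:lowdim} and $z_2\le4p^{-3}$, this gives
\[
\bbE[1/\#V_0]\le p^{-3}+p^{-2}\,\bbP(\dim V_0=2)+\bbP(\dim V_0\le1)\le(1+24+8)p^{-3}.
\]
Therefore $\bbP(\cZ_1(\Phi,B))\le66p^{-3}+\tau^\ell\le70p^{-3}$.
\end{proof}

\subsection{Dependent evaluation points}\label{sec:points}
Put $L:=\lceil\ell/\sqrt{\ln\ell}\rceil$. Then $L=o(\ln n)$, while $\tau^L$ is negligible. We call $(\Phi,B)$ a \emph{separated pair} if $\Phi$ has cost at most $L$, and if $B\subseteq W\cap U$ and the blocks are pairwise disjoint sets of size at least $n^{2/3}$. With such a pair we associate the vector of polynomials
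\[
w(y):=\bigl(\Phi(\{u\})\bigr)_{u\in B}\in\bbF_p[y]^B.
\]

\begin{lemma}\label{lem:span}
Fix $s\ge1$, let $p>n$, and let $(\Phi,B)$ be a separated pair. Outside an event of negligible probability, the entries of $w$ span a space of dimension at least $s$ over $\bbF_p$.
\end{lemma}

\begin{proof}
Outside an event of negligible probability, the sparse vectors $\eta_1,\ldots,\eta_i$ are all nonzero. Condition on them. For $T\subseteq W$, put $\pi(T):=\prod_{l\le i}\sum_{u\in B_l\setminus T}\eta_l(u)$. Choose a set $T$ which contains one vertex from the support of each $\eta_l$ with zero sum, and no other vertices. Then $\#T\le L$, and $\pi(T)\ne0$ in $\bbF_p$ because $p>n$.

Since $B$ and the blocks are disjoint, the coefficients of $\Phi(\{u\})$, counted from the top, are
\[
c_m(u)=(-1)^m\sum_{\#\cM=m}\pi\bigl({\textstyle\bigcup}\cM\bigr)\prod_{e\in\cM}X_e ,
\]
where $\cM$ runs over the matchings of the complete graph on $W\setminus\{u\}$. If the entries of $w$ span a space of dimension less than $s$, then a nontrivial combination of the $s$ functions $c_m$ with $\#T<m\le\#T+s$ vanishes on $B$. There are at most $p^s$ combinations. It thus suffices to show that a fixed one, say $f$, vanishes on $B$ with negligible probability.

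Let $m$ be the largest index which occurs in $f$. Extend $T$ to a set $\{v_1,\ldots,v_m\}$ using vertices of $W\setminus U$. Let $\xi_l:=(X_{v_lu})_{u\in B}$, let $\xi_l'$ be an independent copy, and put $\zeta_l:=\xi_l-\xi_l'$. We decouple as in \cite{CTV}. By $m$ applications of the Cauchy--Schwarz inequality, $\bbP(f|_B=0)^{2^m}$ is at most the probability that $f|_B=0$ for all $2^m$ ways of choosing between the $\xi_l$ and the $\xi_l'$. In the alternating sum over these choices, only the matchings which join every $v_l$ to $B$ survive. They have exactly $m$ edges and satisfy $\pi(\bigcup\cM)=\pi(T)$. Hence
\begin{equation}\label{eq:decouple}
\bbP(f|_B=0)^{2^m}\le\bbP\bigl(\Pi_{[m]}(u)=0\text{ for all }u\in B\bigr),
\end{equation}
where $\Pi_I(u)\in\bbF_p$ is the sum of $\prod_{l\in I}\zeta_l(u_l)$ over all choices of distinct $u_l\in B\setminus\{u\}$, $l\in I$.

Let $\Pi_I$ be the same sum with $B$ in place of $B\setminus\{u\}$. Then $\Pi_I(u)=\Pi_I-\sum_{l\in I}\zeta_l(u)\Pi_{I\setminus\{l\}}(u)$. By induction,
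\[
\Pi_{[m]}(u)=\sum_{I\subseteq[m]}(-1)^{\#I}(\#I)!\;\Pi_{[m]\setminus I}\prod_{l\in I}\zeta_l(u).
\]
This is a multilinear polynomial in $(\zeta_1(u),\ldots,\zeta_m(u))$ whose coefficients do not depend on $u$. Its top coefficient is $\pm m!\ne0$, so it is nonzero somewhere on $\{0,1\}^m$. The event on the right of \eqref{eq:decouple} therefore requires some point of $\{0,1\}^m$ to be attained by no $u\in B$. This has probability at most $2^m\exp(-(\alpha/2)^m\#B)$. As $m=o(\ln n)$, we obtain $\bbP(f|_B=0)\le\exp(-\sqrt n)$.
\end{proof}

Call a tuple $(a_1,\ldots,a_r)$ of distinct elements of $\bbF_p$ a \emph{circuit} of $w$ if the vectors $w(a_1),\ldots,w(a_r)$ are linearly dependent and every proper subfamily is independent. The next lemma is a counting version of the fact that a general secant of a nonplanar curve is not a trisecant; compare \cite[Section IV.3]{Hartshorne}.

\begin{lemma}\label{lem:secant}
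Let $r\ge3$ and $p>n\ge4$. Let $w$ be a vector of polynomials over $\bbF_p$ of degree at most $n$ whose entries span a space of dimension at least $r+1$. Then $w$ has at most $8n^2p^{r-2}$ circuits of length $r$.
\end{lemma}

\begin{proof}
Fix $a_4,\ldots,a_r$ and pass to the quotient by the span of $w(a_4),\ldots,w(a_r)$. This lowers the dimension spanned by the entries by at most $r-3$, and turns a circuit of length $r$ into one of length three. So we may assume that $r=3$.

Choose $f_1,\ldots,f_4$ in the span of the entries with distinct orders of vanishing $e_1,\ldots,e_4\le n$ at the origin, and let $f:=(f_1,\ldots,f_4)$. Its Wronskian $\operatorname{Wr}(f)$ is nonzero, since its lowest coefficient is a nonzero multiple of $\prod_{i<j}(e_j-e_i)$. Define $D(b,c):=\det(f(b),f'(b),f(c),f'(c))$. Taylor expansion gives
\[
D(b,b+z)\equiv\frac{z^4}{12}\operatorname{Wr}(f)(b)\bmod z^5.
\]
So $D$ is a nonzero polynomial of degree at most $4n$, and has at most $4np$ zeros in $\bbF_p^2$. For given $b$ and $c$, some linear form annihilates $w(b)$ and $w(c)$ but not the polynomial vector $w$. At most $n$ values of $a$ thus have $w(a)$ in the span of $w(b)$ and $w(c)$. Hence at most $4n^2p$ circuits $(a,b,c)$ have $D(b,c)=0$.

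Now fix $a$, and consider the system of equations $w(a)\wedge w(b)\wedge w(c)=0$ in the unknowns $b,c$. At a circuit we have $w(a)=\beta w(b)+\gamma w(c)$ with $\beta\gamma\ne0$. The two partial derivatives of the system there are
\[
-\beta\,w(b)\wedge w(c)\wedge w'(b)\qquad\text{and}\qquad-\gamma\,w(b)\wedge w(c)\wedge w'(c).
\]
If $D(b,c)\ne0$, they are linearly independent, and $(b,c)$ is an isolated solution over $\overline{\bbF}_p$. The equations have degree at most $2n$, so there are at most $4n^2$ isolated solutions by B\'ezout's inequality \cite[Section 12.3]{Fulton}. Summing over $a$ gives at most $4n^2p$ further circuits.
\end{proof}

\begin{lemma}\label{lem:rank}
Fix $k\ge1$, let $p>n$, and let $(\Phi,B)$ be a separated pair. Write $\rho(a)$ for the rank of $w(a_1),\ldots,w(a_k)$. Then
\[
\sum_{\substack{a_1,\ldots,a_k\in\bbF_p\\ \text{distinct}}}\bbE\bigl[p^{-\rho(a)}-p^{-k}\bigr]=O(n^{k+2}/p).
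\]
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the event that the entries of $w$ span a space of dimension at least $k+1$. Its complement makes a negligible contribution, by Lemma~\ref{lem:span} and $p\le n^A$.

Let $C_r$ be the number of circuits of length $r$. The functionals $f\mapsto f(a)$ and $f\mapsto f(a)-cf(b)$, where $a\ne b$, are admissible. Lemma~\ref{lem:one} therefore gives $\bbE[C_1]\le70p^{-2}$ and $\bbE[C_2]\le70$. Together with Lemma~\ref{lem:secant}, this shows that
\begin{equation}\label{eq:circuits}
\bbE[C_r\mathbf 1_{\mathcal S}]=O(n^2p^{r-2})\qquad\text{for }1\le r\le k.
\end{equation}
Only tuples of rank $\rho<k$ contribute to the sum. Such a tuple contains a circuit of some length $r$. It contains $\rho-r+1$ further points whose vectors, together with those of the circuit, span all the others. On $\mathcal S$, each remaining point can be chosen in at most $n$ ways, since it is a root of a nonzero combination of the entries of $w$. So the number of tuples of rank $\rho$ is $O(n^k\sum_rC_rp^{\rho-r+1})$. Multiply by $p^{-\rho}$, sum over $\rho$, and apply \eqref{eq:circuits}.
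\end{proof}

\subsection{Combining the estimates}\label{sec:combine}
\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix disjoint sets $B_1,\ldots,B_L\subseteq U$, each partitioned into $2h$ parts of size $\lceil n^{2/3}\rceil$. Let $\Phi_i$ be the system with vertex set $[n-i]$ and blocks $B_1,\ldots,B_i$. Then $\Phi_0(\emptyset)=M_G\bmod p$, and $\Phi_{i+1}$ is the system $\Phi_i^+$ formed with the block $B_{i+1}$. For $i<L$ and each part $B'$ of $B_{i+1}$, the pair $(\Phi_i^-,B')$ is separated.

Let $\Lambda:\bbF_p[y]\to\bbF_p^k$ be a linear map. Put $\varepsilon_i:=\max_c|\bbP(\Lambda\Phi_i(\emptyset)=c)-p^{-k}|$. For a part $B'$ of $B_{i+1}$, let $\rho$ be the rank of the vectors $\Lambda\Phi_i^-(\{u\})$ with $u\in B'$, and put
\[
\delta_i(\Lambda,B'):=\bbE\bigl[p^{-\rho}-p^{-k}\bigr].
\]
Apply Lemma~\ref{lem:compare} to \eqref{eq:expand} with $S=\emptyset$ and $V=\bbF_p^k$. At least $h$ of the parts have no exceptional vertex, and $\dim V_0\ge\rho$ for each of them. Hence $\varepsilon_i\le h^{-1}\sum_{B'}\delta_i(\Lambda,B')+\tau(p^{-k}+\varepsilon_{i+1})$. Since $\varepsilon_L\le1$, iteration gives
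\begin{equation}\label{eq:final}
\max_c\bigl|\bbP(\Lambda M_G=c)-p^{-k}\bigr|\le2\tau p^{-k}+\tau^L+\sum_{i<L}\frac{\tau^i}{h}\sum_{B'}\delta_i(\Lambda,B').
\end{equation}
The coefficients of the terms $\delta_i(\Lambda,B')$ sum to at most four, and $\tau^L$ is negligible.

For (1), let $\Lambda$ be reduction modulo $Q$. As $\deg Q\le2$, the composition of $\Lambda$ with any nonzero linear form on $\bbF_p^k$ is admissible. Exactly $p^{k-\rho}-1$ of these compositions vanish on all $\Phi_i^-(\{u\})$ with $u\in B'$. So Lemma~\ref{lem:one} gives $\delta_i(\Lambda,B')\le70p^{-3}$, and (1) follows from \eqref{eq:final}.

For (2), let $\Lambda$ be evaluation at $a_1,\ldots,a_k$ and sum \eqref{eq:final} over all tuples of distinct points. By Lemma~\ref{lem:rank}, the total is at most $2\tau+p^k\tau^L+O(n^{k+2}/p)$. This is $O(1/\ln n)$ when $p\ge n^{k+3}$.

For (3), write
\[
m_N(G)=m^\circ+\sum_{u\in U}X_{nu}\,g_u,\qquad g_u:=m_{N-1}(G-n-u),
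\]
where $m^\circ$ and the $g_u$ do not depend on $(X_{nu})_{u\in U}$. Condition on all other edges. Let $d=n^{o(1)}$ be a product of $\lceil2\ln\ell\rceil$ distinct primes in $[\ell,2\ell]$. Fix $q:=\lceil n^{1/4}\rceil$ disjoint subsets of $U$ of size $\lceil n^{2/3}\rceil$. Apply Lemma~\ref{lem:one} to each of them, with the system $\Phi_0^-$ and the functional $f\mapsto f(0)$. By Markov's inequality, outside an event of probability $O(\ell^{-3}\ln\ell)$, every prime $p\mid d$ fails to divide at least $q/2$ of the $g_u$.

In that case, for every nonzero $c\in\bbZ/d\bbZ$, at least $q/2$ of the residues $cg_u$ are nonzero. By \eqref{eq:char} and $1-\cos(2\pi/d)\ge8/d^2$, each nontrivial Fourier coefficient of the conditional law of $m_N(G)\bmod d$ is at most $\exp(-2\alpha q/d^2)$ in absolute value. This law is therefore uniform up to a negligible error. The proportion of squares modulo $d$ is $\prod_{p\mid d}(p+1)/(2p)\le(3/5)^{2\ln\ell}\le1/\ell$, which proves (3).
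\end{proof}

\section{Future work}\label{sec:future}
Given Theorem~\ref{thm:main}, Conjecture~\ref{conj} asks to show that neither $\operatorname{disc}(M_G)$ nor $m_N(G)\operatorname{disc}(M_G)$ is likely to be a square. It would suffice to find a prime which divides the discriminant exactly once and does not divide $m_N(G)$. Theorem~\ref{thm:local}(1) gives the expected number of double roots in $\bbF_p$. However, our estimates do not exclude an additional repeated factor of large degree modulo the same prime.

A second question concerns sparse graphs. Two isolated vertices already force $M_G(0)=0$, so irreducibility fails when the edge probability is at most $(1-\varepsilon)\ln(n)/n$. We expect it to hold above $(1+\varepsilon)\ln(n)/n$. Our proof does not reach that range: each level of the recursion in Lemma~\ref{lem:few} shrinks the set of available vertices, and sparser graphs need more levels.

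\begin{thebibliography}{99}
\bibitem{BKK} L.~Bary-Soroker, D.~Koukoulopoulos, and G.~Kozma. Irreducibility of random polynomials: general measures. \emph{Inventiones mathematicae}, 2023.
\bibitem{BBK} G.~Blachar, E.~Breuillard, and G.~Kozma. Galois groups of random polynomials of large degree. arXiv:2609.40123, 2026.
\bibitem{BV} E.~Breuillard and P.P.~Varj\'u. Irreducibility of random polynomials of large degree. \emph{Acta Mathematica}, 2019.
\bibitem{Cameron} P.J.~Cameron. \emph{Permutation Groups}. Cambridge University Press, 1999.
\bibitem{CLL} X.~Chen, X.~Li, and H.~Lian. The matching energy of random graphs. \emph{Discrete Applied Mathematics}, 2015.
\bibitem{CTV} K.P.~Costello, T.~Tao, and V.~Vu. Random symmetric matrices are almost surely nonsingular. \emph{Duke Mathematical Journal}, 2006.
\bibitem{CT} Cureton and Thorner. Report: A quasi-Riemann hypothesis for Dedekind zeta functions. Axiom Math preprint, hexagon:2610.00200v2, 2026.
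\bibitem{Eberhard} S.~Eberhard. The characteristic polynomial of a random matrix. \emph{Combinatorica}, 2022.
\bibitem{FJSS} A.~Ferber, V.~Jain, A.~Sah, and M.~Sawhney. Random symmetric matrices: rank distribution and irreducibility of the characteristic polynomial. \emph{Mathematical Proceedings of the Cambridge Philosophical Society}, 2023.
\bibitem{Fulton} W.~Fulton. \emph{Intersection Theory}. Springer, second edition, 1998.
\bibitem{GG} C.D.~Godsil and I.~Gutman. On the theory of the matching polynomial. \emph{Journal of Graph Theory}, 1981.
\bibitem{Halasz} G.~Hal\'asz. Estimates for the concentration function of combinatorial number theory and probability. \emph{Periodica Mathematica Hungarica}, 1977.
\bibitem{Hartshorne} R.~Hartshorne. \emph{Algebraic Geometry}. Springer, 1977.
\bibitem{HL} O.J.~Heilmann and E.H.~Lieb. Theory of monomer-dimer systems. \emph{Communications in Mathematical Physics}, 1972.
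\bibitem{HKS1} Z.~Hunter, M.~Kwan, and L.~Sauermann. Exponential anticoncentration of the permanent. arXiv preprint, 2025.
\bibitem{HKS2} Z.~Hunter, M.~Kwan, and L.~Sauermann. Permanents of random matrices over finite fields.  arXiv preprint, 2026.
\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic Number Theory}. American Mathematical Society, 2004.
\bibitem{KKS} J.~Kahn, J.~Koml\'os, and E.~Szemer\'edi. On the probability that a random $\pm1$-matrix is singular. \emph{Journal of the American Mathematical Society}, 1995.
\bibitem{Kogler} C.~Kogler. The Odlyzko--Poonen conjecture on irreducibility of random polynomials. arXiv:2609.26771, 2026.
\bibitem{Liu} B.~Liu. Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis. arXiv:2610.26835, 2026.
\bibitem{Maples} K.~Maples. Singularity of random matrices over finite fields. arXiv:1012.2372, 2010.
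\bibitem{Nathanson} M.B.~Nathanson. \emph{Additive Number Theory: Inverse Problems and the Geometry of Sumsets}. Springer, 1996.
\bibitem{NW} H.H.~Nguyen and M.M.~Wood. Random integral matrices: universality of surjectivity and the cokernel. \emph{Inventiones mathematicae}, 2022.
\bibitem{OpenAI} OpenAI. The Quasi-Riemann Hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$. Preprint, 2026.
\bibitem{TV} T.~Tao and V.~Vu. On the permanent of random Bernoulli matrices. \emph{Advances in Mathematics}, 2009.
\bibitem{Vu} V.~Vu. Recent progress in combinatorial random matrix theory. \emph{Probability Surveys}, 2021.
\end{thebibliography}

\end{document}
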